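\documentclass[11pt]{article}
\usepackage[top=1in,bottom=1in,left=1.25in,right=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corol}[theo]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{A Perron-Frobenius theorem for $p$-energies\\ on finitely ramified fractals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the eigenforms of the renormalization map for $p$-energies,
$1<p<\infty$, on any connected post-critically finite self-similar set with
any weights. When they exist, they are parametrized by an open orthant whose
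dimension is less than the number of boundary points, and uniqueness is
equivalent to an irreducibility condition. The power algorithm always
converges, to an eigenform or to a periodic orbit.
\end{abstract}

\section{Introduction}\label{intro}

Let $K$ be a compact connected metric space with more than one point, and let
$F_i:K\to K$, $i\in S$, be finitely many continuous injections with
$K=\bigcup_iF_i(K)$. For a word $w=w_1\cdots w_n\in W_n:=S^n$ put
$F_w:=F_{w_1}\circ\cdots\circ F_{w_n}$, and call $K_w:=F_w(K)$ a \emph{cell} of
level $n$. We assume that the largest diameter of a cell of level $n$ tends to
$0$, and that there is a finite set $V_0\subset K$, with $|V_0|\ge2$, such that
\begin{equation}\label{finram}
K_v\cap K_w\subset F_v(V_0)\cap F_w(V_0),\qquad K_w\cap V_0\subset F_w(V_0)
\end{equation}
for all $n$ and all distinct $v,w\in W_n$. Every connected post-critically
finite (p.c.f.) self-similar set is of this kind \cite[\S1.3]{Kig}. Put
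$V_n:=\bigcup_{w\in W_n}F_w(V_0)$ and $V_*:=\bigcup_nV_n$.

Fix $p\in(1,\infty)$ and weights $s_i>0$, and let $s_w:=s_{w_1}\cdots s_{w_n}$.
A \emph{form} is a function $Q:\R^{V_0}\to[0,\infty)$ such that $Q^{1/p}$ is a
seminorm whose kernel consists of the constants. The forms make up a convex
cone $\cM$. If $f$ is defined on a set containing $V_0$, then $Q(f)$ stands for
$Q(f|_{V_0})$. The \emph{renormalization map} $\T:\cM\to\cM$ is given by
\begin{equation}\label{defT}
Q^{(n)}(f):=\sum_{w\in W_n}s_wQ(f\circ F_w),\qquad
\T Q(u):=\min\{Q^{(1)}(f):\ f\in\R^{V_1},\ f|_{V_0}=u\}.
\end{equation}
An \emph{eigenform} is a solution $E\in\cM$ of $\T E=\lambda E$. For such an $E$
the sums $\lambda^{-n}E^{(n)}(f)$ increase with $n$. Their limit is a
self-similar $p$-energy, which plays on $K$ the role of $\int|\nabla f|^p$. So
the number of eigenforms tells us to what extent the $p$-Laplacian of $K$ is
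canonical.

For $p=2$ and quadratic forms this question is well understood. On nested
fractals Lindstr\o m \cite{Lin} constructed a symmetric eigenform, and Sabot
\cite{Sab} proved that it is unique. Metz studied $\T$ with Hilbert's metric
\cite{Met96}, and found a continuum of non-symmetric eigenforms on the Vicsek
set \cite{Met93}. Peirone proved convergence of the iterates \cite{Pei00} and a
necessary and sufficient condition for uniqueness \cite{Pei14}. These works use
that the forms vary in a finite dimensional cone and that harmonic extension is
linear. For $p\ne2$ both facts fail.

Herman, Peirone and Strichartz \cite{HPS} proved that eigenforms exist for all
$p$ on fractals of Sierpi\'nski gasket type, and left uniqueness open. Cao, Gu
and Qiu \cite{CGQ} gave existence criteria for general p.c.f.\ sets, and proved
existence on affine nested fractals. Kajino and Shimizu \cite{KS25} report a
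strong comparison principle on p.c.f.\ sets, with applications to very
symmetric examples. Yang \cite{Yang} recently proved uniqueness on the
Sierpi\'nski carpet, which is infinitely ramified. As far as we know, for
$p\neq2$ and a general p.c.f.\ set there has been no criterion for uniqueness,
no description of the set of eigenforms (which was not known to be finite
dimensional), and no convergence theorem for the iterates of $\T$.

We settle these three questions. Our main theorem says that, on the part of
$\cM$ that matters for the dynamics, $\T$ acts like a permutation matrix. Write
$[k]:=\{1,\ldots,k\}$.

\begin{theo}\label{maintheo}
Suppose that $\T$ has an eigenform, with eigenvalue $\lambda$. Then there exist
an integer $k$ with $1\le k\le|V_0|-1$, a permutation $\tau$ of $[k]$, and a map
$t\mapsto Q_t$ from $\R_{>0}^k$ to $\cM$, with the following properties.
\begin{enumerate}
\item $Q_{ct}=cQ_t$ for $c>0$, and $Q_t\le Q_{t'}$ if and only if $t\le t'$.
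\item $\T Q_t=\lambda Q_{t\circ\tau}$, where $(t\circ\tau)_j:=t_{\tau(j)}$.
\item If $(R_m)_{m\ge0}$ is a sequence of forms lying between two fixed forms,
and $\T R_{m+1}=\lambda R_m$ for all $m$, then $R_0=Q_t$ for some $t$.
\end{enumerate}
In particular, the eigenforms are exactly the $Q_t$ for which $t$ is constant on
each cycle of $\tau$.
\end{theo}

No symmetry is assumed, the weights are arbitrary, and the forms need not be
Markovian, differentiable or strictly convex. The bound on $k$ is sharp.
Theorem~\ref{criterion} shows that the eigenform is unique up to a factor if and
only if any two invariant cones of the harmonic extension maps meet.
Theorem~\ref{connected} gives sufficient conditions that can be read off from
the geometry. For example, uniqueness holds for all weights if $|V_0|\le3$ and
$K\setminus V_0$ is connected. That theorem also contains uniqueness within the
class of \emph{symmetric} forms. This statement overlaps with the work reported
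in \cite{KS25}, and we do not claim it as new for the examples treated there.
Corollary~\ref{power} gives the convergence of the iterates from every initial
form.

Our statements are modelled on those of Friedland, Gaubert and Han \cite{FGH} for
nonnegative multilinear forms. In both settings the problem is read as an eigenproblem for a
homogeneous monotone map, which is nonexpansive in Hilbert's metric. A
linearization at an eigenvector then reduces uniqueness, and convergence of the
power algorithm, to irreducibility and primitivity. In \cite{FGH} the
linearization is a Jacobian matrix, used through theorems of Nussbaum
\cite{Nus88}. Here it comes from Theorem~\ref{rankone}, which says that any two
functions of finite energy are infinitesimally proportional. For $p=2$ this is
Hino's theorem on martingale dimension \cite{Hin08,Hin13}. From \cite{Hin13} we
take the idea of blowing up to a harmonic map and studying the image of its
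energy measure. For images of $p$-energy measures see also \cite{EM}.

The paper is arranged as follows. In \S\ref{sec-harm} we choose a reference
eigenform and study its harmonic functions. Theorem~\ref{maintheo} is proved in
\S\ref{sec-main}, and the uniqueness criteria in \S\ref{sec-ext}. In
\S\ref{sec-algo} we treat the power algorithm. In \S\ref{sec-ex} we apply the
results to nested fractals and show that the bounds cannot be improved.

\section{Eigenforms and harmonic functions}\label{sec-harm}

By (\ref{finram}) we have $V_n\subset V_{n+1}$ and $V_*\cap K_w=F_w(V_*)$, and a
function on $V_n$ can be extended to $V_*$ independently in each cell of level
$n$. Hence $\T^nQ(u)$ is the minimum of $Q^{(n)}$ over the extensions of $u$ to
$V_n$. Since $K$ is connected, $Q^{(n)}$ vanishes only on the constants of
$\R^{V_n}$. The union of the cells of level $n$ that contain a point $x$ is a
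connected neighbourhood of $x$, and these sets form a neighbourhood base.

Any two forms are comparable, and order intervals of $\cM$ are compact for
locally uniform convergence. This convergence is the same as uniform convergence
of the ratios on nonconstant functions. The map $\T$ is homogeneous, monotone and
superadditive, so
\begin{equation}\label{nonexp}
\alpha Q\le R\le\beta Q\quad\Longrightarrow\quad
\alpha\T^nQ\le\T^nR\le\beta\T^nQ .
\end{equation}
Thus $\T$ is continuous, and nonexpansive for Hilbert's metric
$\dist(Q,R)=\log\max(Q/R)+\log\max(R/Q)$. It also follows that all eigenforms
have the same eigenvalue. From now on we assume that an eigenform exists. Except
in \S\ref{sec-ex}, we divide the weights by $\lambda$, so that $\lambda=1$. Then
every orbit of $\T$ stays in an order interval.

A \emph{symmetry group} is a group $G$ of homeomorphisms of $K$ preserving $V_0$,
such that for $g\in G$ and $i\in S$ there are $g'\in G$ and $j\in S$ with
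$g\circ F_i=F_j\circ g'$ and $s_j=s_i$. If $Q$ is $G$-invariant, then
$Q^{(n)}(f\circ g)=Q^{(n)}(f)$, and so $\T Q$ is $G$-invariant.

Call a form $Q$ \emph{contractive} if
\begin{equation}\label{contr}
Q(\Gamma_1(u,v))+Q(\Gamma_2(u,v))\le Q(u)+Q(v)
\end{equation}
for every map $(\Gamma_1,\Gamma_2):\R^2\to\R^2$ that is $1$-Lipschitz in the
$\ell_p$ norm. This is a special case of the generalized contraction property of
\cite{KS24}. We shall use three instances of it:
\begin{gather}
Q\big((|u|^p+|v|^p)^{1/p}\big)\le Q(u)+Q(v),\label{c1}\\
Q(u\wedge t)+Q(u\vee t)\le Q(u),\qquad t\in\R,\label{c2}\\
Q(u-v)\le\delta\big(Q(u)+Q(v)\big)
+C_\delta\Big(Q(u)+Q(v)-2Q\big(\tfrac{u+v}2\big)\Big),\qquad\delta>0.\label{c3}
\end{gather}
Here $C_\delta$ is chosen so that (\ref{c3}) holds for real $u,v$ and
$Q=|\cdot|^p$, which is possible by strict convexity and compactness. Moving the
last term to the left and dividing by $\delta+C_\delta$ turns (\ref{c3}) into
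(\ref{contr}) for a linear map.

The next lemma uses the averaging argument of \cite{KZ,CGQ}.

\begin{lemma}\label{reference}
There is a contractive eigenform $E$ that is invariant under every symmetry
group.
\end{lemma}
\begin{proof}
The form $D(u):=\sum_{x,y\in V_0}|u(x)-u(y)|^p$ is contractive and invariant.
Both properties are preserved by positive combinations, by limits and by $\T$.
(For contractivity under $\T$, apply $\Gamma_1,\Gamma_2$ to minimizing extensions
of $u$ and $v$.) The averages $D_N:=N^{-1}\sum_{n<N}\T^nD$ stay in an order
interval and satisfy $\T D_N\ge D_N+N^{-1}(\T^ND-D)$. A limit point $\bar D$
therefore has $\T\bar D\ge\bar D$, and $\T^n\bar D$ increases to an eigenform.
\end{proof}

Fix this $E$. For $f:V_*\to\R$ the sequence $E^{(n)}(f)$ is nondecreasing. Let
$\cE(f)$ be its limit, and $\cF:=\{f:\cE(f)<\infty\}$. Then $\cE^{1/p}$ is a
seminorm on $\cF$ vanishing only on the constants, $\cE$ satisfies
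(\ref{contr}), and
\[
\cE(f)=\sum_{w\in W_n}s_w\cE(f\circ F_w).
\]
We say that $f_j\to f$ \emph{in energy} if $\cE(f_j-f)\to0$. This implies
pointwise convergence modulo constants.

A function $h$ is \emph{harmonic} if $\cE(h)=E(h)$. In that case every
$h\circ F_w$ is harmonic. By successive minimization, each $u\in\R^{V_0}$ has a
harmonic extension $Hu$. By (\ref{c3}), $Hu$ is unique and depends continuously
on $u$ in energy. So the harmonic functions of energy at most $1$ form a compact
set modulo constants. For $f\in\cF$ write $Hf:=H(f|_{V_0})$, and define $H_nf$ by
$(H_nf)\circ F_w=H(f\circ F_w)$ for $w\in W_n$. We have $\cE(H_nf)=E^{(n)}(f)$ and
$\cE(\frac12(f+H_nf))\ge E^{(n)}(f)$. Hence (\ref{c3}) gives
\begin{equation}\label{approx}
\sum_{w\in W_n}s_w\cE\big(f\circ F_w-H(f\circ F_w)\big)=\cE(f-H_nf)\to0 .
\end{equation}
In particular $\cF$ has a countable subset that is dense in energy.

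\begin{lemma}\label{maxprinc}
Let $h$ be harmonic.
\begin{enumerate}
\item $\min_{V_0}h\le h\le\max_{V_0}h$.
\item If $h\ge0$, and $h$ has a zero in $F_w(V_0)$ but none in
$F_w(V_0)\cap V_0$, then $h=0$ on $F_w(V_0)$.
\item $h$ extends continuously to $K$.
\item If $K\setminus V_0$ is connected and $h$ is nonconstant, then $h$ attains
its minimum only on $V_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
1. Let $M=\max_{V_0}h$. By (\ref{c2}),
$\cE(h\wedge M)+\cE(h\vee M)\le\cE(h)\le\cE(h\wedge M)$. So $h\vee M$ is constant.
The minimum is handled by passing to $-h$.

2. Let $w\in W_n$, let $\phi$ be the indicator of $V_n\setminus V_0$, and put
$h_t:=(h^p+t^p\phi)^{1/p}$ on $V_n$ for $t>0$. As $h_t=h$ on $V_0$, we have
$E^{(n)}(h_t)\ge E^{(n)}(h)$. By (\ref{c1}),
$E(h_t\circ F_v)\le E(h\circ F_v)+O(t^p)$ for each $v\in W_n$. Therefore
$E(h_t\circ F_w)\ge E(h\circ F_w)-O(t^p)$. Let $u=h\circ F_w|_{V_0}$ and
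$Z=\{u=0\}$. The hypothesis gives $h_t\circ F_w=u+t1_Z+O(t^p)$. Since $E$ is
locally Lipschitz,
\[
E(u+t1_Z)\ge E(u)-O(t^p).
\]
The left side is convex in $t$ and $p>1$, so it is at least $E(u)$ for all
$t\ge0$. If $u\ne0$, let $t_0$ be its least positive value. Then
$u+t_01_Z=u\vee t_0$ and $u\wedge t_0$ is nonconstant, so (\ref{c2}) gives
$E(u+t_01_Z)<E(u)$. This is a contradiction.

3. Choose $n_0$ such that no cell of level $n_0$ contains two points of $V_0$.
Let $h$ be nonconstant and $w\in W_{n_0}$. If $h$ attained both its minimum and
its maximum on $F_w(V_0)$, then by part 2 it would attain both on
$F_w(V_0)\cap V_0$, which is impossible. By compactness there is $\eta<1$,
independent of $h$ and $w$, with $\osc_{F_w(V_0)}h\le\eta\osc_{V_0}h$. Iterating
and using part 1, we see that the oscillation of $h$ on $V_*\cap K_w$ tends to
$0$ uniformly with the level of $w$. The claim follows.

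4. Let $\min h=0$, and suppose $h(x)=0$ with $x\notin V_0$. A small cell $K_w$
containing $x$ misses $V_0$. By part 1, $h$ has a zero in $F_w(V_0)$, so $h=0$ on
$K_w$ by parts 2 and 1. Thus the zeros of $h$ form an open and closed subset of
the connected dense set $K\setminus V_0$, and $h=0$.
\end{proof}

\section{Proof of the main theorem}\label{sec-main}

Let $\Sigma=S^{\mathbb N}$, with shift $\sigma$ and cylinders $[w]$. Write
$\omega|n$ for the first $n$ letters of $\omega$, and let $\pi(\omega)$ be the
point of $\bigcap_nK_{\omega|n}$. Continuous functions on $K$ are regarded as
functions on $\Sigma$ through $\pi$. The \emph{energy measure} of $f\in\cF$ is the
measure on $\Sigma$ with
\[
\mu_f[w]=s_w\cE(f\circ F_w).
\]
For every Borel set $B$, the function $f\mapsto\mu_f(B)^{1/p}$ is a seminorm.
This holds for finite unions of cylinders by Minkowski's inequality, and in
general by approximation. So convergence in energy implies convergence of the
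energy measures in total variation.

Choose a sequence $(f_j)$ dense in energy, and put
$\nu:=\sum_j2^{-j}\mu_{f_j}/(1+\cE(f_j))$. A set is $\nu$-null exactly when it is
null for all $\mu_f$. Every element of $\cF$ has the form $f\circ F_i$ with
$f\in\cF$. Hence, for each $i\in S$,
\begin{equation}\label{shift}
\mu_f(iB)=s_i\mu_{f\circ F_i}(B),\qquad\qquad \nu(iB)=0\iff\nu(B)=0 .
\end{equation}
Subsets of $\Sigma$ will be considered modulo $\nu$-null sets.

Put $|df|:=(d\mu_f/d\nu)^{1/p}$. For a pair $f=(f^1,f^2)\in\cF^2$ and $a\in\R^2$,
let
\begin{equation}\label{defN}
N^f_\omega(a):=\lim_{n\to\infty}
\left(\frac{\mu_{a\cdot f}[\omega|n]}{\nu[\omega|n]}\right)^{1/p}.
\end{equation}
By martingale convergence, for almost every $\omega$ the limit exists for all
rational $a$. The terms are seminorms in $a$, so it then exists for all $a$ and
is a seminorm. For each $a$ it equals $|d(a\cdot f)|$ almost everywhere.

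\begin{lemma}\label{chain}
Let $h=(h^1,h^2)$ be a pair of harmonic functions and $\Psi\in C^1(\R^2)$. Then
$\Psi(h)\in\cF$, and $|d\Psi(h)|(\omega)=N^h_\omega(\nabla\Psi(h(\omega)))$ almost
everywhere.
\end{lemma}
\begin{proof}
Since $E$ is comparable to the form $D$ in the proof of Lemma~\ref{reference},
we have
\[
\mu_{\Phi(h)}[w]\le CL^p(\mu_{h^1}[w]+\mu_{h^2}[w])
\]
whenever $\Phi$ is $L$-Lipschitz on $h(K_w)$. Thus $\Psi(h)\in\cF$. Now take
$w=\omega|n$ and $\Phi(y)=\Psi(y)-\nabla\Psi(h(\omega))\cdot y$. As $h$ is
continuous, $L\to0$ when $n\to\infty$. Divide by $\nu[\omega|n]$ and use the
triangle inequality.
\end{proof}

\begin{lemma}\label{goodcell}
Let $\mu$ be a finite measure on $\Sigma$, let $\mu(B)>0$ and $\varepsilon>0$, and
let finitely many functions $f\in\cF$ be given. For every large $n$ there is
$w\in W_n$ with $\mu[w]>0$ such that, for all the given $f$,
\[
\mu([w]\setminus B)\le\varepsilon\mu[w],\qquad
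s_w\cE\big(f\circ F_w-H(f\circ F_w)\big)\le\varepsilon\mu[w].
\]
\end{lemma}
\begin{proof}
By martingale convergence, the cylinders of level $n$ that satisfy the first
inequality have total measure at least $\mu(B)/2$ for large $n$. By
(\ref{approx}), the total measure of those that violate the second tends to $0$.
\end{proof}

\begin{theo}\label{rankone}
For every $f\in\cF^2$, the seminorm $N^f_\omega$ has a nonzero kernel for almost
every $\omega$.
\end{theo}
\begin{proof}
Suppose not. Write $\mu^f:=\mu_{f^1}+\mu_{f^2}$ and
$\tilde N_\omega:=N^f_\omega/(|df^1|^p+|df^2|^p)^{1/p}$. Then
$d\mu_{a\cdot f}/d\mu^f=\tilde N_\omega(a)^p$, and
$\tilde N_\omega(a)\le|a_1|+|a_2|$. The seminorms with this bound form a compact
metric space, and $\tilde N_\omega$ is a norm with positive $\mu^f$-measure. So
there is a norm $N$ such that, for every $\varepsilon>0$, the set
\[
B_\varepsilon:=\Big\{\omega:\ \sup_{|a|\le1}|\tilde N_\omega(a)^p-N(a)^p|
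<\varepsilon\Big\}
\]
has positive $\mu^f$-measure. The convex function $N^p$ is differentiable almost
everywhere and is constant on no line. Hence it has two points of
differentiability $a^1,a^2\neq0$ at which its gradients $\xi^1,\xi^2$ are linearly
independent.

Apply Lemma~\ref{goodcell} to $\mu^f$, to $B_\varepsilon$, and to the functions
$f^1,f^2,a^1\cdot f,a^2\cdot f$. Put $g:=(s_w/\mu^f[w])^{1/p}f\circ F_w$. Then
$\mu^g$ is a probability measure. For $|a|\le1$, the measure
$\mu_{a\cdot g}-N(a)^p\mu^g$ has total variation $O(\varepsilon)$. Each of
$g^1,g^2,a^1\cdot g,a^2\cdot g$ differs from a harmonic function by a function of
energy at most $\varepsilon$. Let $\varepsilon\to0$. By compactness, $g$ converges
in energy along a subsequence to a pair $h$ of harmonic functions such that
\[
\mu^h(\Sigma)=1,\qquad \mu_{a\cdot h}=N(a)^p\mu^h\quad(a\in\R^2),\qquad
a^1\cdot h\text{ and }a^2\cdot h\text{ are harmonic}.
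\]

Let $\gamma$ be the image of $\mu^h$ under $h$. It is a probability measure on
$\R^2$ with compact support. Let $P$ be the finite set $h(V_0)$. If
$\psi\in C^1(\R^2)$ vanishes on $P$, then $a^i\cdot h+\psi(h)$ has the same
boundary values as the harmonic function $a^i\cdot h$. So Lemma~\ref{chain} gives
\begin{equation}\label{minimal}
\int N(a^i+\nabla\psi)^p\,d\gamma\ \ge\ N(a^i)^p,\qquad i=1,2.
\end{equation}
Replace $\psi$ by $t\psi$ and differentiate at $t=0$. We obtain
$\int\xi^i\cdot\nabla\psi\,d\gamma=0$ for $i=1,2$. Thus the distributional gradient
of $\gamma$ vanishes on the connected open set $\R^2\setminus P$, and $\gamma$ is a
constant multiple of Lebesgue measure there. The constant is $0$, because the
support is compact. So $\gamma(P)=1$. Now choose $\psi$ with $\psi=0$ and
$\nabla\psi=-a^1$ on $P$. Then (\ref{minimal}) reads $0\ge N(a^1)^p$, which is
false.
\end{proof}

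\begin{corol}\label{multiplier}
Let $\mu'_f$, $f\in\cF$, be measures on $\Sigma$ such that
$f\mapsto\mu'_f[w]^{1/p}$ is a seminorm for each $w$, and
$c\mu_f\le\mu'_f\le C\mu_f$. Then there is a function $\theta$, with
$c\le\theta\le C$, such that $\mu'_f=\theta\mu_f$ for all $f$.
\end{corol}
\begin{proof}
For almost every $\omega$ there is a least $j$ with $|df_j|(\omega)>0$. For this
$j$ put $\theta(\omega):=(d\mu'_{f_j}/d\nu)(\omega)/|df_j|(\omega)^p$. Given $f$,
form the seminorms (\ref{defN}) of the pair $(f,f_j)$, once with $\mu$ and once
with $\mu'$. They have the same kernel, which is nonzero by
Theorem~\ref{rankone}. Two seminorms on $\R^2$ with the same nonzero kernel are
proportional. Hence $d\mu'_f/d\nu=\theta|df|^p$ almost everywhere.
\end{proof}

\begin{lemma}\label{carrier}
Let $h$ be harmonic, with $\mu_h$ carried by $B$. Then $\mu_f(B)\ge\cE(h)$ for
every $f\in\cF$ with $f=h$ on $V_0$. Consequently, at most $|V_0|-1$ nonconstant
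harmonic functions can have mutually singular energy measures.
\end{lemma}
\begin{proof}
Put $\phi=f-h$. Since $\mu_h(B^c)=0$, we have
$\mu_{h+t\phi}(B^c)=|t|^p\mu_\phi(B^c)$. Therefore
\[
\mu_{h+t\phi}(B)\ge\cE(h)-|t|^p\mu_\phi(B^c),
\]
with equality at $t=0$. The left side is convex in $t$ and $p>1$, so its minimum
is at $t=0$. Take $t=1$.

Let $h_1,\ldots,h_r$ be nonconstant and harmonic, with mutually singular energy
measures. If $r\ge|V_0|$, then one of them, say $h_1$, agrees on $V_0$ with a
linear combination $f$ of the others and of a constant. Choose $B$ carrying
$\mu_{h_1}$ and null for the other $\mu_{h_j}$. Then $\mu_f(B)=0<\cE(h_1)$, a
contradiction.
\end{proof}

By (\ref{shift}), the map $\theta\mapsto\theta\circ\sigma$ is well defined and
injective on $L^\infty(\nu)$. Call $A\subset\Sigma$ a \emph{tail set} if for every
$n$ there is a Borel set $A^{(n)}$ with $A=\sigma^{-n}A^{(n)}$. The tail sets form
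a Boolean algebra, and $A\mapsto\sigma^{-1}A$ is an injective endomorphism of it.

\begin{lemma}\label{atoms}
The algebra of tail sets is finite, and has $k\le|V_0|-1$ atoms $A_1,\ldots,A_k$.
There is a permutation $\tau$ with $\sigma^{-1}A_{\tau(j)}=A_j$. For each $j$
there is a harmonic function $h_j$ of energy $1$ whose energy measure is carried
by $A_j$.
\end{lemma}
\begin{proof}
Let $A_1,\ldots,A_r$ be disjoint non-null tail sets. For each $n$ the sets
$A_j^{(n)}$ are disjoint too. For each $j$ pick $f\in\cF$ with $\mu_f(A_j)>0$, and
apply Lemma~\ref{goodcell} to $\mu_f$, $A_j$ and $f$, using the same large $n$ for
all $j$. Normalizing $f\circ F_w$, we obtain $g_j\in\cF$ with
\[
\cE(g_j)=1,\qquad\mu_{g_j}(A_j^{(n)})\ge1-\varepsilon,\qquad
\cE(g_j-Hg_j)\le\varepsilon .
\]
Let $\varepsilon\to0$ along a subsequence, so that each $g_j$ converges in energy
to a harmonic function $h_j$. For $i\ne j$, the total variation of
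$\mu_{g_i}-\mu_{g_j}$ tends to $2$. So the probability measures $\mu_{h_j}$ are
mutually singular, and $r\le|V_0|-1$ by Lemma~\ref{carrier}.

The algebra is therefore finite, and an injective endomorphism of it permutes the
atoms. Finally, repeat the construction for the atoms, taking $n$ to be a multiple
of the order of $\tau$. Then $A_j^{(n)}=A_j$, and in the limit $\mu_{h_j}(A_j)=1$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{maintheo}]
For $t\in\R_{>0}^k$ define
\begin{equation}\label{defQt}
\cE_t(f):=\sum_{j=1}^kt_j\mu_f(A_j),\qquad
Q_t(u):=\inf\{\cE_t(f):\ f\in\cF,\ f|_{V_0}=u\}.
\end{equation}
Then $Q_t^{1/p}$ is a seminorm, and $(\min t)E\le Q_t\le(\max t)E$. So $Q_t$ is a
form. It is homogeneous and monotone in $t$. Lemma~\ref{carrier} shows that
\begin{equation}\label{readoff}
Q_t(h_j)=t_j ,
\end{equation}
and part 1 follows. By (\ref{shift}),
$\sum_is_i\mu_{f\circ F_i}(A_{\tau(j)})=\mu_f(A_j)$. Hence
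$\sum_is_i\cE_t(f\circ F_i)=\cE_{t\circ\tau}(f)$. Minimizing first inside the
cells of level $1$, and then over the values on $V_1$, gives part 2.

For part 3, let $cE\le R_m\le CE$ and $R_m=\T R_{m+1}$. For $f\in\cF$ the numbers
$R_{m+n}^{(n)}(f)$ increase with $n$. Call their limit $\cR_m(f)$. Then
$\cR_m^{1/p}$ is a seminorm, and
\[
c\,\cE\le\cR_m\le C\cE,\qquad\cR_m(f)=\sum_is_i\cR_{m+1}(f\circ F_i).
\]
So $\mu^m_f[w]:=s_w\cR_{m+n}(f\circ F_w)$, for $w\in W_n$, defines a measure. By
Corollary~\ref{multiplier}, $\mu^m_f=\theta_m\mu_f$ with $c\le\theta_m\le C$. For
every Borel set $B$,
\[
\int_{iB}\theta_m\,d\mu_f=s_i\mu^{m+1}_{f\circ F_i}(B)
=\int_{iB}\theta_{m+1}\circ\sigma\,d\mu_f .
\]
Thus $\theta_m=\theta_{m+1}\circ\sigma$, and $\theta_0=\theta_m\circ\sigma^m$ for
all $m$. The sets $\{\theta_0>b\}$ are therefore tail sets, and $\theta_0$ takes a
constant value $t_j>0$ on each $A_j$. This means that $\cR_0=\cE_t$.

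We have $R_0(f)\le\cR_0(f)$ for all $f\in\cF$. Equality holds if $f$ is obtained
from its boundary values by successive minimizing extensions to
$V_1,V_2,\ldots$, and this $f$ lies in $\cF$ because $c\,\cE\le\cR_0$. Hence
$R_0=Q_t$. Applying part 3 to a constant sequence, and then parts 1 and 2, gives
the last assertion.
\end{proof}

\begin{corol}\label{automatic}
Every eigenform is contractive. In particular, it is Markovian and strictly
convex modulo constants.
\end{corol}
\begin{proof}
Inequality (\ref{contr}) holds for $f\mapsto\mu_f[w]$ for each $w$. Hence it holds
for $f\mapsto\mu_f(B)$ for each Borel set $B$, for $\cE_t$, and for $Q_t$.
\end{proof}

\section{Extension: irreducibility and uniqueness}\label{sec-ext}

Let $X$ be the quotient of $\R^{V_0}$ by the constants. The \emph{harmonic
extension maps} $L_i:X\to X$ are given by $L_iu:=(Hu)\circ F_i|_{V_0}$. They are
continuous, odd and homogeneous, but in general not linear. An \emph{invariant
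cone} is a closed set $Y\subset X$, containing a nonzero point, that is mapped
into itself by all the $L_i$ and by multiplication by real numbers. Two invariant
cones \emph{meet} if they have a nonzero point in common.

The following result corresponds to the fact that the multiplicity of the
eigenvalue $1$ of a stochastic matrix is the number of its final classes. For
quadratic forms, compare \cite{Pei14}.

\begin{theo}\label{criterion}
The number $\ell$ of cycles of $\tau$ is the largest size of a family of invariant
cones no two of which meet. In particular, the eigenform is unique up to a factor
if and only if any two invariant cones meet.
\end{theo}
\begin{proof}
A set $A$ with $\sigma^{-1}A=A$ is a tail set. So the minimal non-null sets with
this property are the $\ell$ unions of atoms along the cycles of $\tau$. For such
an $A$, the set $\{u:\mu_{Hu}(A^c)=0\}$ is an invariant cone, by (\ref{shift}) and
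Lemma~\ref{atoms}. No two of these $\ell$ cones meet.

Conversely, let $Y$ be an invariant cone. Choose a dense sequence $(u_j)$ in $Y$,
and put $B:=\bigcup_j\{|d(Hu_j)|>0\}$. This is a non-null set, and it carries
$\mu_{Hu}$ for every $u\in Y$. For $u\in Y$ we have
$\mu_{Hu}(\sigma^{-1}B^c)=\sum_is_i\mu_{HL_iu}(B^c)=0$. Hence
$B\subset\sigma^{-1}B$, and the increasing union $A_Y:=\bigcup_n\sigma^{-n}B$
satisfies $\sigma^{-1}A_Y=A_Y$. It remains to prove that $Y$ and $Y'$ meet
whenever $A_Y\cap A_{Y'}$ is non-null.

In that case $\sigma^{-n}(B\cap B')$ is non-null for some $n$, and so is
$B\cap B'$. Thus there are harmonic functions $h,h'$, with boundary values in
$Y$ and $Y'$, such that $|dh|$ and $|dh'|$ are both positive on a non-null set. By
Theorem~\ref{rankone} there are a point $\omega$ of this set and $c\ne0$ with
\[
\frac{\cE((h-ch')\circ F_{\omega|n})}{\cE(h\circ F_{\omega|n})}\to0 .
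\]
The denominator equals $E(h\circ F_{\omega|n})$, and $E\le\cE$. Divide the
boundary values of $h\circ F_{\omega|n}$ and of $ch'\circ F_{\omega|n}$ by the
$p$-th root of the denominator. We get sequences in $Y$ and in $Y'$ with a common
nonzero limit point.
\end{proof}

When $K\setminus V_0$ is connected, the atoms can be told apart on the boundary.

\begin{lemma}\label{port}
Let $K\setminus V_0$ be connected. Two nonconstant harmonic functions with
mutually singular energy measures cannot attain their minima at the same point.
\end{lemma}
\begin{proof}
Suppose that $h,g\ge0$ are such functions, with $h(q)=g(q)=0$. Let $\delta>0$ be
smaller than all positive values of $h$ and $g$ on $V_0$. Choose a $C^1$ function
$\chi:\R\to[0,1]$ that is positive exactly on $(0,\delta)$. Then
$f:=h\,(1-\chi(g))$ equals $h$ on $V_0$. Let $B$ carry $\mu_h$, with $\mu_g(B)=0$.
On $B$ we have $N^{(h,g)}_\omega(a)=|a_1|\,|dh|(\omega)$ almost everywhere. So
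Lemmas~\ref{carrier} and~\ref{chain} give
\[
\cE(h)\le\mu_f(B)=\int(1-\chi(g))^p\,d\mu_h .
\]
Hence $\mu_h\{0<g<\delta\}=0$. In the same way $\mu_g\{0<h<\delta\}=0$.

Consider the open subset $O:=\{0<h<\delta,\ 0<g<\delta\}$ of $K$. Both functions
are constant on each cell contained in $O$, so they are locally constant on $O$.
By Lemma~\ref{maxprinc}(4), $O$ contains all points of $K\setminus V_0$ close to
$q$. Pick $x\in O$. The set $\{y\in K:h(y)=h(x),\ g(y)=g(x)\}$ is closed. It lies
in $O$, so it is also open. It does not contain $q$, which contradicts the
connectedness of $K$.
\end{proof}

\begin{theo}\label{connected}
Let $K\setminus V_0$ be connected.
\begin{enumerate}
\item We have $k\le|V_0|/2$. In particular, $k=1$ if $|V_0|\le3$.
\item If each point of $V_0$ is fixed by some $F_i$, then $\tau$ is the identity.
\item If a symmetry group $G$ is transitive on $V_0$, then every $G$-invariant
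$Q_t$ is a multiple of $E$.
\item If a symmetry group $G$ is primitive on $V_0$, and one can always take
$g'=g$ in the definition of a symmetry group, then $k=1$.
\end{enumerate}
\end{theo}
\begin{proof}
Let $P_j$ be the set of $q\in V_0$ at which some nonconstant harmonic function,
with energy measure carried by $A_j$, attains its minimum. The functions $h_j$ and
$-h_j$ show that $|P_j|\ge2$. By Lemma~\ref{port} the $P_j$ are disjoint. This
proves part 1.

For part 2, let $h_j$ attain its minimum at $q=F_i(q)$. Then $h_j\circ F_i$ is
harmonic and attains its minimum at $q$. It is nonconstant by
Lemma~\ref{maxprinc}(4), and its energy measure is carried by $A_{\tau(j)}$ by
(\ref{shift}). So $q\in P_j\cap P_{\tau(j)}$, and $\tau(j)=j$.

For part 3, let $Q_t$ be $G$-invariant, and suppose that $t_{j'}<t_j=\max t$.
Choose $g\in G$ such that $f:=h_j\circ g$ and $h_{j'}$ attain their minima at the
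same point. As $E$ is $G$-invariant, $f$ is harmonic of energy $1$. By
(\ref{readoff}), $\max t=Q_t(f)\le\cE_t(f)$, which forces $\mu_f(A_{j'})=0$. This
contradicts Lemma~\ref{port}. So $t$ is constant, and $Q_t=t_1E$.

For part 4, each $g\in G$ defines a permutation $\tilde g$ of $S$ by
$g\circ F_i=F_{\tilde g(i)}\circ g$. Let $\tilde g$ act on $\Sigma$ letter by
letter. It commutes with $\sigma$, and $\mu_{f\circ g}(B)=\mu_f(\tilde gB)$. So it
preserves null sets and permutes the atoms. It follows that $G$ permutes the
disjoint sets $P_j$. Thus $P_1$ is a block with at least two points, and by
primitivity $P_1=V_0$.
\end{proof}

\section{Algorithmic aspects}\label{sec-algo}

Fix a nonconstant $u_0\in\R^{V_0}$. Starting from any form $U_0$, the power
algorithm computes
\[
U_{n+1}:=\frac{\T U_n}{\T U_n(u_0)},\qquad n=0,1,2,\ldots
\]
It does not require $\lambda$ to be known. Let $d$ be the order of $\tau$.

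\begin{corol}\label{power}
For every $Q\in\cM$, the sequence $\lambda^{-nd}\T^{nd}Q$ converges to some $Q_t$.
Hence the power algorithm converges to a periodic orbit whose period divides $d$.
It converges to an eigenform from every initial form if and only if $\tau$ is the
identity, and then $\T U_n(u_0)\to\lambda$.
\end{corol}
\begin{proof}
Take $\lambda=1$. The orbit of $Q$ stays in a compact order interval. By a
diagonal argument there are multiples $n_j\to\infty$ of $d$ such that, for each
$m\ge0$, the forms $\T^{n_j-m}Q$ converge to a form $R_m$. By continuity,
$R_m=\T R_{m+1}$. Theorem~\ref{maintheo} gives $R_0=Q_t$, and so $\T^dR_0=R_0$.
Given $\varepsilon\in(0,1)$, we have
\[
(1-\varepsilon)Q_t\le\T^{n_j}Q\le(1+\varepsilon)Q_t
\]
for some $j$. By (\ref{nonexp}) the same bounds hold for $\T^{n_j+nd}Q$, for all
$n\ge0$. This proves the first assertion. The others follow by normalizing. If
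$\tau$ is not the identity, start from a $Q_t$ whose $t$ has distinct entries.
\end{proof}

\begin{corol}\label{powerconn}
Let $K\setminus V_0$ be connected. Suppose that $|V_0|\le3$, or that each point of
$V_0$ is fixed by some $F_i$. Then $\lambda^{-n}\T^nQ$ converges to an eigenform
for every $Q\in\cM$.
\end{corol}
\begin{proof}
By Theorem~\ref{connected}, $\tau$ is the identity.
\end{proof}

The choice $Q(u)=\sum_{x,y}|u(x)-u(y)|^p$ is of particular interest. For it,
$\T^nQ(u)$ is the least discrete $p$-energy of an extension of $u$ to the
approximating graph of level $n$. Under the hypotheses of
Corollary~\ref{powerconn}, these minima, multiplied by $\lambda^{-n}$, converge
without averaging and without passing to a subsequence.

\section{Examples and remarks}\label{sec-ex}

We begin with nested fractals, taken with equal weights. On such a set each point
of $V_0$ is the fixed point of one $F_i$ and lies in no other cell of level $1$.
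The reflections exchanging two points of $V_0$ belong to a symmetry group, which is
therefore transitive on $V_0$; see \cite{Lin} and \cite[\S3.8]{Kig}. An eigenform
exists for every $p$ by \cite{CGQ}.

It is well known that $K\setminus V_0$ is connected, and we recall why. Choose
$q\in V_0$ and a component $C$ of $K\setminus\{q\}$ containing as many points of
$V_0$ as possible. Then $C\supset V_0\setminus\{q\}$. Otherwise the connected set
$C\cup\{q\}$ would avoid some point of $V_0$ and contain more points of $V_0$ than
$C$. Let $F_i(q)=q$, and let $K'$ be the union of the other cells of level $1$.
The set $F_i(C)\cup K'$ is connected, avoids $q$ and contains
$V_0\setminus\{q\}$, so it lies in $C$. Hence
$K\setminus\{q\}=\bigcup_nF_i^n(K')\subset C$. By symmetry, $K\setminus\{q\}$ is
connected for every $q\in V_0$. Each $q$ thus has small connected punctured
neighbourhoods $F_i^n(K\setminus\{q\})$, and a disconnection of $K\setminus V_0$
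would extend to one of $K$.

Theorem~\ref{connected} and Corollary~\ref{powerconn} now give the following.

\begin{corol}
On a nested fractal with equal weights, for every $p\in(1,\infty)$, the eigenforms
are parametrized by $\R_{>0}^k$ for some $k\le|V_0|/2$. Exactly one ray of them is
symmetric, and the power algorithm converges from every initial form.
\end{corol}

The Sierpi\'nski gasket in any dimension, and the pentagasket, are generated by
homotheties, and their symmetry groups are primitive on $V_0$. By
Theorem~\ref{connected}(4), their eigenform is unique among all forms, symmetric
or not. On the planar gasket $|V_0|=3$. So for \emph{every} choice of weights that
admits an eigenform, this eigenform is unique up to a factor and is the limit of
the power algorithm.

Uniqueness can fail for every $p$. Let $K$ be the Vicsek set, generated by five
homotheties of ratio $1/3$, with corners $q_1,\ldots,q_4$ in cyclic order and
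$s_i=1$. As in \cite{Met93} for $p=2$, put
\[
R_t(u)=\min_{c\in\R}\Big(t_1\sum_{j=1,3}|u(q_j)-c|^p
+t_2\sum_{j=2,4}|u(q_j)-c|^p\Big).
\]
The network of level $1$ joins its centre to each corner by three equal edges in
series, and its other edges are dead ends. Hence $\T R_t=3^{1-p}R_t$ for all
$t_1,t_2>0$. Here $k=2=|V_0|/2$. So Theorem~\ref{connected}(1) is sharp, and
primitivity cannot be weakened to transitivity in Theorem~\ref{connected}(4).

Next we show that the bound in Theorem~\ref{maintheo} is attained and that periods
do occur. Let $e_1,\ldots,e_m$ be the standard basis of $\R^m$, and
$V_0=\{0,e_1,\ldots,e_m\}$. Let $K$ be the attractor of the maps
\[
F_0(x)=\frac x2,\qquad
F_j(x)=\frac{1+x_j}2\,e_j+\frac14\sum_{l\ne j}x_le_l,\quad j\in[m],
\]
with $s_i=1$. These maps preserve the convex hull of $V_0$. The cells $K_0$ and
$K_j$ meet only at $e_j/2$, and the $K_j$ with $j\in[m]$ are disjoint. So $K$ is
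connected and (\ref{finram}) holds. The forms
$R_t(u)=\sum_jt_j|u(e_j)-u(0)|^p$ satisfy $\T R_t=2^{1-p}R_t$. They make up an
$m$-dimensional family of eigenforms, so $k=m=|V_0|-1$. Now replace each $F_i$ by
$F_i\circ\Pi$, where $\Pi e_j=e_{\kappa(j)}$ for a permutation $\kappa$ of $[m]$.
The set $K$ is unchanged, and $\T R_t=2^{1-p}R_{t\circ\kappa^{-1}}$. So the order
of any permutation of $|V_0|-1$ letters occurs as a period of the power algorithm.

For $p=2$, the form $E$ of Lemma~\ref{reference} is quadratic, and hence so is
every $Q_t$. Together with Corollary~\ref{automatic}, this shows that all
eigenforms in $\cM$ are then Dirichlet forms.

Finally, we note two things that are not proved here. The existence of an
eigenform is a hypothesis throughout; it can fail, and we refer to
\cite{Sab,CGQ} for criteria. Also, Corollary~\ref{power} rests on compactness and
gives no rate. We do not know whether the convergence is always geometric, as it
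is for the weakly primitive polynomial maps of \cite{FGH}.

\begin{thebibliography}{99}

\bibitem{CGQ} S. Cao, Q. Gu and H. Qiu, $p$-energies on p.c.f.\ self-similar sets,
\emph{Adv. Math.} 405 (2022), 108517.

\bibitem{EM} S. Eriksson-Bique and M. Murugan, On the energy image density
conjecture of Bouleau and Hirsch, arXiv:2510.13659.

\bibitem{FGH} S. Friedland, S. Gaubert and L. Han, Perron-Frobenius theorem for
nonnegative multilinear forms and extensions, \emph{Linear Algebra Appl.} 438
(2013), 738--749.

\bibitem{HPS} P. E. Herman, R. Peirone and R. S. Strichartz, $p$-energy and
$p$-harmonic functions on Sierpinski gasket type fractals, \emph{Potential Anal.}
20 (2004), 125--148.

\bibitem{Hin08} M. Hino, Martingale dimensions for fractals, \emph{Ann. Probab.}
36 (2008), 971--991.

\bibitem{Hin13} M. Hino, Upper estimate of martingale dimension for self-similar
fractals, \emph{Probab. Theory Related Fields} 156 (2013), 739--793.

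\bibitem{KS24} N. Kajino and R. Shimizu, Contraction properties and
differentiability of $p$-energy forms with applications to nonlinear potential
theory on self-similar sets, arXiv:2404.13668.

\bibitem{KS25} N. Kajino and R. Shimizu, $p$-Energy forms on fractals: recent
progress, arXiv:2501.09002.

\bibitem{Kig} J. Kigami, \emph{Analysis on Fractals}, Cambridge Tracts in
Mathematics 143, Cambridge University Press, 2001.

\bibitem{KZ} S. Kusuoka and X. Y. Zhou, Dirichlet forms on fractals: Poincar\'e
constant and resistance, \emph{Probab. Theory Related Fields} 93 (1992), 169--196.

\bibitem{Lin} T. Lindstr\o m, Brownian motion on nested fractals, \emph{Mem. Amer.
Math. Soc.} 83 (1990), no.~420.

\bibitem{Met93} V. Metz, How many diffusions exist on the Vicsek snowflake?,
\emph{Acta Appl. Math.} 32 (1993), 227--241.

\bibitem{Met96} V. Metz, Renormalization contracts on nested fractals, \emph{J.
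Reine Angew. Math.} 480 (1996), 161--175.

\bibitem{Nus88} R. D. Nussbaum, Hilbert's projective metric and iterated nonlinear
maps, \emph{Mem. Amer. Math. Soc.} 75 (1988), no.~391.

\bibitem{Pei00} R. Peirone, Convergence and uniqueness problems for Dirichlet
forms on fractals, \emph{Boll. Unione Mat. Ital.} (8) 3-B (2000), 431--460.

\bibitem{Pei14} R. Peirone, Uniqueness of eigenforms on fractals II,
arXiv:1401.7000.

\bibitem{Sab} C. Sabot, Existence and uniqueness of diffusions on finitely
ramified self-similar fractals, \emph{Ann. Sci. \'Ecole Norm. Sup.} (4) 30 (1997),
605--673.

\bibitem{Yang} M. Yang, On the uniqueness of $p$-energy on the Sierpi\'nski
carpet, arXiv:2610.26720.

\end{thebibliography}

\end{document}
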